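# Bulk Universality for Hecke Operators with Few Generators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We add up $(\log N)^A$ independent Haar elements of an arbitrary infinite irreducible compact subgroup of $\mathrm U(N)$, together with their inverses. We prove that the resulting matrix obeys the semicircle law almost down to the level spacing and has Wigner–Dyson bulk statistics. The symmetry class is the type of the representation. For $\mathrm{SU}(2)$ this yields the GOE and GSE spacing laws predicted by Gamburd, Jakobson and Sarnak, provided that the number of generators is at least a power of $\log N$.

## 1. Introduction and motivation

Wigner proposed random matrices as a model for the level statistics of complicated quantum systems. The rigorous explanation of universality goes back to Dyson [D]: when Gaussian noise is added to a matrix, its eigenvalues reach local equilibrium long before their density changes. Erdős and Schnelli [ES] and Landon and Yau [LY] proved this for general initial densities, and [LSY] obtained it at fixed energy. Bulk universality is now known far beyond Wigner matrices. Recent examples are very sparse Erdős–Rényi graphs [HK], random regular graphs [HHW, O] and polynomials in Wigner matrices [Po]. A characterization by loop equations [BH] has provided a second route.

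All these ensembles of $N\times N$ matrices contain at least of order $N$ random variables, and the proofs use them to obtain self-averaging. A quantum system, in contrast, typically has few parameters and a very large Hilbert space. Pechukas and Yukawa [Pe, Y] argued heuristically that varying these parameters should equilibrate the levels.

A clean test case was introduced by Gamburd, Jakobson and Sarnak [GJS]. Take $g_1,\dots,g_k\in\mathrm{SU}(2)$ and consider the Hecke operator $\sum_a(\pi(g_a)+\pi(g_a)^*)$ in the irreducible representation $\pi$ of dimension $N$. It has only $3k$ parameters. Their experiments indicate that, for generic $g_a$, the spacings follow the GOE law for odd $N$ and the GSE law for even $N$. Much is known about such operators on large scales. This includes spectral gaps [AR, BG], the global density [BS] and strong convergence [BC]. The comparison theorems of [BBvH, BvH] resolve the spectrum on the scale of a power of $1/k$. We know of no published result that reaches the level spacing.

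In the present paper we prove the predicted statistics as soon as $k\ge(\log N)^A$. The proof uses nothing about the group except that it is infinite and irreducible. The result can thus be read as a microscopic form of the Alon–Roichman theorem: polylogarithmically many random elements, which are known to produce a spectral gap, also produce Dyson's threefold way.

We replace the Dyson Brownian motion by a flow on the group with one Brownian motion per generator. The main work is to show that this degenerate noise acts like free noise on every scale. Several known ideas enter. We move the spectral parameter along characteristics, as in [HL, vSW], and we follow products of resolvents along the flow, as in [CES, YY]. We represent free noise by creation operators [VDN], and we measure freeness by the size of crossing terms, as in [BBvH]. At the end we couple two Dyson Brownian motions, following [BEYY, LY].

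*Notational conventions:* We set $L:=\log N$ and $\langle Y\rangle:=N^{-1}\operatorname{Tr}Y$. Constants $c,C>0$ depend only on the numbers $\kappa,\mathfrak b$ of Theorem 2.1. In particular, they do not depend on the exponents $A_i$ introduced below. We write $X\prec Y$ for $X\le L^CY$, also for Hermitian matrices. An event holds *with high probability* (w.h.p.) if its complement has probability $O(N^{-p})$ for every $p$. The semicircle density is $\rho_{sc}$, its Stieltjes transform is $m$, and $G(z):=(H-z)^{-1}$. The unnormalized Hilbert–Schmidt norm is $\|\cdot\|_{HS}$.

## 2. Main results

### 2.1 The model

Let $\mathbb G\subset\mathrm U(N)$ be an infinite closed subgroup that acts irreducibly on $\mathbb C^N$. Put $\beta=1$ if $\mathbb G$ preserves a nondegenerate symmetric bilinear form, $\beta=4$ if it preserves a symplectic form, and $\beta=2$ otherwise. For independent Haar elements $U_1,\dots,U_k\in\mathbb G$, set
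$$H:=\frac1{\sqrt{2k}}\sum_{a=1}^k(U_a+U_a^*).$$
Let $\lambda_1\le\dots\le\lambda_{\tilde N}$ be the eigenvalues of $H$. For $\beta=4$ they come in equal pairs; we list each pair once, so that $\tilde N=N/2$. Otherwise $\tilde N=N$.

We write $W_\beta$ for an $N\times N$ GOE, GUE or GSE matrix with limiting density $\rho_{sc}$. Its bulk limit, with unit intensity, is $\mathrm{Sine}_\beta$, and $p_\beta$ is the Gaudin–Mehta spacing density.

### 2.2 Main result

**Theorem 2.1.** *For every $\kappa\in(0,1)$ and $\mathfrak b>0$ there is $A$ with the following property. Consider any sequence of groups as above, of a fixed type $\beta$, with $N\to\infty$ and $(\log N)^A\le k\le N^{\mathfrak b}$. Fix an interval $I\subset[-2+\kappa,2-\kappa]$ of positive length.*

1. *W.h.p., every interval $I'\subset I$ of length at least $(\log N)^A/N$ satisfies*
$$\Big|\frac{\#\{i:\lambda_i\in I'\}}{\tilde N}-\int_{I'}\rho_{sc}\Big|\le\frac{|I'|}{\log N}.$$
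2. *If $x$ is uniform in $I$ and independent of $H$, then $\sum_i\delta_{\tilde N\rho_{sc}(x)(\lambda_i-x)}$ converges in law to $\mathrm{Sine}_\beta$.*
3. *For every bounded continuous function $\mathcal O$, in probability,*
$$\frac1{\#\{i:\lambda_i\in I\}}\sum_{\lambda_i\in I}\mathcal O\big(\tilde N\rho_{sc}(\lambda_i)(\lambda_{i+1}-\lambda_i)\big)\longrightarrow\int_0^\infty\mathcal O(s)p_\beta(s)\,\mathrm ds .$$

**Corollary 2.2.** *Let $g_1,\dots,g_k$ be independent Haar elements of $\mathrm{SU}(2)$, with $k$ as above. In the irreducible representation of dimension $N$, the unfolded bulk spacings of their Hecke operator converge to the GOE law along odd $N$ and to the GSE law along even $N$.*

Indeed, these representations are orthogonal for odd $N$ and symplectic for even $N$. The odd case is the averaging operator of $k$ random rotations acting on spherical harmonics.

**Remark 2.3.** The group may vary with $N$ and need not be connected. For example, take $\mathbb G=\mathrm U(1)\cdot\pi(\Gamma)$, with $\pi$ an irreducible representation of a finite group $\Gamma$. The theorem then gives GUE statistics in each large irreducible block of a random Cayley graph whose generators carry random phases.

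**Remark 2.4.** The question in [GJS] concerns fixed $k$, and we do not settle that case. We also do not treat finite groups without phases, the spectral edge, or a fixed energy.

### 2.3 Strategy of the proof of Theorem 2.1

We perturb each $U_a$ along a one-parameter subgroup, by a Gaussian angle of variance $t$. This preserves the law of $H$. To first order it adds a Gaussian combination of $k$ matrices $A_a$.

In Section 3 we formulate conditions which say that the $A_a$, compressed to a spectral window of width $\eta$, resemble free semicircular variables. In Section 4 we check them for $\eta$ equal to a negative power of $L$.

Section 5 is the core of the paper. We show that a perturbation with $t\asymp\eta$ carries the conditions from scale $\eta$ to scale $\eta/K$, with $K$ a power of $L$. Since almost $L$ steps are needed, the errors must not be amplified. The resolvent expansion has about $K$ relevant orders, but the existing errors affect only the first $O(L)$ of them. Compression to the smaller window then reduces the errors by nearly $\sqrt K$.

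In Section 6 the window contains polylogarithmically many levels. There the noise has the covariance of $W_\beta$, and Dyson's mechanism applies.

## 3. Concepts

### 3.1 The flow on the group

Let $\mathfrak g\ne0$ be the Lie algebra of $\mathbb G$. Take a standard Gaussian vector in $\mathrm i\mathfrak g$, truncate its operator norm and rescale it. By Schur's lemma and the noncommutative Khintchine inequality, this produces a random $D\in\mathrm i\mathfrak g$ with $\mathbb ED^2=1$ and $\|D\|\le L$. Attach an independent copy $D_a$ to each $U_a$, and call $(U_a,D_a)_a$ the *state*. Let $Y_a,A_a,B_a$ be the value and the first two derivatives at $\theta=0$ of
$$2^{-1/2}\big(\mathrm e^{\mathrm i\theta D_a}U_a+U_a^*\mathrm e^{-\mathrm i\theta D_a}\big).$$
Given independent standard Gaussians $g_a$, the *move* of variance $t$ replaces $U_a$ by $\mathrm e^{\mathrm i\sqrt t g_aD_a}U_a$. It preserves the law of the state.

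For $\beta\neq2$, the invariant form defines a transposition $Y\mapsto Y^\sharp$ that fixes $H$ and all $A_a$. Schur orthogonality gives
$$\mathbb EU=0,\qquad\mathbb EUYU^*=\langle Y\rangle,\qquad\mathbb E|\langle YU\rangle|^2=N^{-2}\langle Y^*Y\rangle .\tag{3.1}$$
Moreover, $\mathbb EUYU$ is $0$ for $\beta=2$ and $\pm Y^\sharp/N$ otherwise.

### 3.2 Localization to a spectral window

Fix $C_0$ such that $C_0\operatorname{Im}m(z)\ge4$ for $|\operatorname{Re}z|\le2-\kappa/4$ and $0\le\operatorname{Im}z\le2$. For an energy $E$ and a scale $\eta$, define
$$t:=C_0\eta,\quad n:=Nt,\quad\tau:=n^{-1}\operatorname{Tr},\quad R:=|G(E+\mathrm i\eta)|,\quad\varrho:=tR,\quad f_z:=R^{-1}G(z).$$
The spectral parameter ranges over
$$\mathcal D(E,\eta):=\{z:\ \eta\le|\operatorname{Im}z|\le1+\sqrt\eta,\ \ |\operatorname{Re}z-E|\le\sqrt\eta\,|\operatorname{Im}z|\}.$$
There $\|f_z\|\le C$ and $\tau(\varrho f_z)=\langle G(z)\rangle$. Let $L^2$ be the space of matrices with scalar product $\tau(Y^*Y')$ and norm $\|\cdot\|_2$. The localized generators are
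$$X_a:=\sqrt t\,R^{1/2}(A_a-c_a)R^{1/2},$$
where $c_a=c_a(E,\eta)\in\mathbb R$ is determined by $\tau(\varrho X_a)=0$. We associate with them
$$\Phi(Y):=\frac1k\sum_aX_aYX_a,\qquad e(Y):=\frac1k\sum_{a,b}X_aYX_b\otimes|b\rangle\langle a|,\qquad T:=\frac1k\sum_aX_a\otimes X_a .$$
Define $V:\mathbb C^k\to L^2$ by $V|a\rangle:=k^{-1/2}X_a$, and set
$$\Gamma(z,w):=V^*\big(f_z(\cdot)f_w\big)V,\qquad\phi(z,w):=V^*(f_z\varrho f_w).$$

We also view $T$ as a tensor with four indices, of which $1,3$ are row indices and $2,4$ are column indices. A pair of indices is *active* if it consists of a row and a column index, or if $\beta\ne2$. In the latter case $\sharp$ identifies the two kinds of index. Thus $\varrho$ defines a vector $\varrho_{ij}$ for every active pair. Let $\mathfrak B$ be the span of all tensors $\varrho\otimes Y$ and $Y\otimes\varrho$, and of the *pairings* $\varrho_{ij}\varrho_{i'j'}$ built from two complementary active pairs.

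### 3.3 The induction hypotheses

Choose exponents $A_1,A_2,A_3,A_4,A_5,A$ in this order, each sufficiently large in terms of the previous ones. Put
$$K:=L^{A_1},\qquad\zeta:=K^{-A_5},\qquad\eta_\ell:=\zeta^8K^{-\ell},\qquad I_\ell:=\{E:|E|\le2-\kappa/2-\ell L^{-2}\}.$$
Let $\ell_*<L$ be the last level with $n\ge K^{A_3}$, and let $\ell_1$ be the first level with $n\le\zeta^{-1/4}$. At level $\ell$ we use the tolerances
$$\gamma:=K^{A_2}\max\{\zeta,1/n\},\quad\delta_1:=\gamma^{1/4},\quad\delta_2:=\gamma^{1/8},\quad\delta_3:=\gamma^{1/16},\quad\varepsilon:=\gamma^{1/128},\quad\nu:=K^{-A_2/4}\gamma^{1/2}.$$
They increase with $\ell$, and $\varepsilon$ is smaller than any power $K^{-C}$ that occurs below.

A state is *$\ell$-regular* if the following conditions hold with $\eta=\eta_\ell$, for all $E\in I_\ell$ and $z,w\in\mathcal D(E,\eta)$.

* **(H0)** $\|H\|\le L^2$ and $|\operatorname{Im}\langle G(E+\mathrm i\eta)\rangle-\operatorname{Im}m(E)|\le\varepsilon^{1/4}$.
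* **(H1)** $\|\Phi(f_z)-m(z)\varrho\|+\|e(f_z)\|\le\varepsilon$.
* **(H2)** On $L^2$ we have $\|\Phi-\sigma|\varrho\rangle\langle\varrho|\|\le\delta_1$, for a real $\sigma$ with $|\sigma-1|\le(\ell+1)\delta_3/L$. If $\beta=2$, then also $\|T\|\le\delta_1$ on $\mathbb C^N\otimes\mathbb C^N$.
* **(H3)** $\|\Phi(f_z)-\mu\varrho\|_2\le\delta_2$, for some $\mu=\mu(z)$ with $|\mu-m(z)|\le(\ell+1)\delta_3/L$.
* **(H4)** $\|\Gamma(z,w)\|_{HS}\le(1+\ell/L)\gamma$, $\ |\operatorname{Tr}\Gamma(z,w)|\le2+\ell/L$ and $\|\phi(z,w)\|\le\nu$.
* **(H5)** If $\ell\ge\ell_1$, then $\operatorname{dist}_{HS}(T,\mathfrak B)\le h_\ell:=K^{A_2+1-(\ell-\ell_1)/3}+\zeta^{1/2}$.

**Proposition 3.1.** *W.h.p. the state is $\ell$-regular for all $\ell\le\ell_*$.*

We record some consequences of regularity. The spectral theorem gives
$$1\prec\int_\eta^1\operatorname{Im}f_{E+\mathrm iy}\,\frac{\mathrm dy}y .\tag{3.2}$$
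By positivity, (H1), (H3) and (H4) therefore imply
$$\Phi(1)\prec\varrho+\varepsilon,\qquad\|\Phi(1)\|_2+\operatorname{Tr}V^*V\prec1,\qquad\|V\|^2\le\|V^*V\|_{HS}\prec\gamma .\tag{3.3}$$
For a unit vector $\theta\in\mathbb C^k$ and $X_\theta:=\sum_a\theta_aX_a$, we have $X_\theta fX_\theta^*=k\langle\theta|e(f)|\theta\rangle$. Hence
$$\|X_\theta\|^2\prec k\varepsilon .\tag{3.4}$$
Since $\|T\|_{HS}=\|\Phi\|_{HS}=n\|V^*V\|_{HS}$, condition (H5) at level $\ell_1$ follows from (H4). From now on we only use energies at distance at least $L^{-2}/2$ from the ends of $I_\ell$. For them, (H0) gives $\|\varrho\|_2\asymp1$ and $\tau(\varrho)\prec1$.

Suppose that the $X_a$ are changed by Hermitian matrices $\delta X_a$ with
$$k^{-1}\sum_a(\delta X_a)^2\le\xi^2\varrho,\qquad\xi\le1 .\tag{3.5}$$
By Cauchy–Schwarz and (3.3), each of the following changes by $O_\prec(\xi)$:

* $\Phi(F)$ and $e(F)$ in norm, and $\Phi(F)$ in $L^2$, for $\|F\|\le1$;
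* $\Phi$ and $T$ in operator norm;
* $V$ and $T/n$ in Hilbert–Schmidt norm.

### 3.4 Gaussian estimates

We identify $g_a$ with $b_a+b_a^*$ on the bosonic Fock space over $\mathbb C^k$. Let $P(g)$ be a matrix-valued polynomial of degree $d$ and of dimension at most $N^C$. Writing $\mathbb E\operatorname{Tr}(P^*P)^p$ as a vacuum expectation, with $p=\lceil L^4\rceil$, gives
$$\mathbb P\big(\|P(g)\|>\mathrm e\,\|P\|_{\rm Fock}\big)\le\mathrm e^{-L^4}.\tag{3.6}$$
Here the Fock norm is taken on vectors with at most $2pd$ particles.

We also use Pisier's inequality [Pi]: a smooth function $\Xi(g)$ with values in a Hilbert space satisfies
$$\big(\mathbb E\|\Xi-\mathbb E\Xi\|^p\big)^{1/p}\le C\sqrt p\,\Big(\mathbb E\big(\textstyle\sum_a\|\partial_a\Xi\|^2\big)^{p/2}\Big)^{1/p}.\tag{3.7}$$
We apply it with $p=L^2$, to functions whose gradients are bounded by $N^C$. Events of probability $\mathrm e^{-L^4}$ can then be ignored. For the matrix Hoeffding and Khintchine inequalities we refer to [T].

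## 4. The initial scale

**Lemma 4.1.** *W.h.p. the state is $0$-regular. Moreover, with $R_0:=\eta_0|G(E+\mathrm i\eta_0)|$, w.h.p. for all $E\in I_0$,*
$$\Big\|\frac1k\sum_aY_aR_0Y_a\Big\|+\Big\|\frac1k\sum_aB_aR_0B_a\Big\|\prec\sqrt{\eta_0}.\tag{4.1}$$

*Proof.* Call a quantity *negligible* if it is $O_\prec(\eta_0^{-C}\min\{k,N\}^{-1/20})$. Such quantities are at most $\zeta^{10}$. Uniformity in $E$ and $z$ follows by a net argument.

Matrix Hoeffding and (3.1) show that $\|H\|\le L^2$. They also show that the following are negligible, where matrices are normed by $\langle Y^*Y\rangle^{1/2}$:

* the norm of $Y\mapsto k^{-1}\sum_aA_aYA_a-\langle Y\rangle$;
* for $\beta=2$, the norm of $k^{-1}\sum_aA_a\otimes A_a$;
* the norm of $|J|^{-1}(\langle A_aA_b\rangle)_{a,b\in J}$, for any fixed set $J$ of at least $k^{1/4}$ indices.

Let $G^{(a)}$ be the resolvent with the $a$-th summand removed. Expanding $G$ around $G^{(a)}$ in the identity $1+z\langle G\rangle=k^{-1/2}\sum_a\langle Y_aG\rangle$ shows that $\mathbb E(1+z\langle G\rangle+\langle G\rangle^2)$ is negligible. The martingale increments of $\langle G\rangle$ are $O(k^{-1/2}\eta_0^{-2})$. By (3.1), their conditional variances sum to $O(\eta_0^{-6}(N^{-2}+k^{-1}))$. By Freedman's inequality, $\langle G\rangle-\mathbb E\langle G\rangle$ is negligible. Since $\operatorname{Im}\langle G\rangle>0$ in the upper half plane, $\langle G\rangle-m$ is negligible in the bulk.

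Now split the indices into blocks of size comparable to $k^{1/4}$. Removing one or two blocks changes $H$ by $O(k^{-1/4})$, and hence changes $G$ and $R_0$ negligibly. Within a block we may therefore treat $G$ and $R_0$ as fixed and apply matrix Hoeffding. This shows that $k^{-1}\sum_aA_aGA_a-m$ is negligible. For $Z\in\{Y_a,A_a,B_a\}$ and any fixed $\Xi\ge0$ on $\mathbb C^N\otimes\mathcal V$, Cauchy–Schwarz and (3.1) give
$$\mathbb E\,Z\Xi Z\prec(\langle\cdot\rangle\otimes\mathrm{id})(\Xi).\tag{4.2}$$
Since $\langle R_0\rangle^2\le\langle R_0^2\rangle\le C\eta_0$, this proves (4.1).

Next consider $k^{-1}\sum_{a,b}A_aGA_b\otimes|b\rangle\langle a|$ as a block matrix. Its diagonal blocks contribute negligibly. The contribution of the others is at most a constant times the largest norm of
$$e_{JJ'}:=(|J||J'|)^{-1/2}\sum_{a\in J,\,b\in J'}A_aGA_b\otimes|b\rangle\langle a|,\qquad J\ne J'.$$
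We have $e_{JJ'}e_{JJ'}^*=|J|^{-1}\sum_{a\in J}A_a\Xi A_a$, with $\Xi:=|J'|^{-1}\sum_{b,b'\in J'}GA_bA_{b'}G^*\otimes|b\rangle\langle b'|$. After the two blocks are removed from $G$, the matrix $\Xi$ is independent of the block $J$. Its partial trace is negligible by the Gram bound above. So $e_{JJ'}$ is negligible, by (4.2) and matrix Hoeffding.

The Gram bound also makes $k^{-1}\sum_ac_a^2$, $\|\Gamma\|_{HS}$ and $\|\phi\|$ negligible. Finally, $\operatorname{Tr}\Gamma(z,w)-m(z)m(w)$ is negligible. Inserting the weights $R$ costs only powers of $\eta_0$, so (H0)–(H4) hold with $\sigma=1$ and $\mu=m$. ∎

The next lemma linearizes the move on all scales. Primes denote objects after the move.

**Lemma 4.2.** *Fix $\eta\in[1/N,\eta_0]$ and make a move of variance $t'\in[t,2t]$. Then w.h.p., for all $E\in I_0$,*
$$H'=H+\sqrt{t'/k}\sum_ag_aA_a-\frac{t'E}2+\Theta,\qquad\|R^{1/2}\Theta R^{1/2}\|\le\zeta .$$
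*Moreover, $\delta X_a:=\sqrt tR^{1/2}(A_a'-A_a)R^{1/2}$ satisfies (3.5) with $\xi=\zeta$.*

*Proof.* Note that $\varrho\le C_0R_0$. By Taylor's formula,
$$\Theta=\frac{t'}{2\sqrt k}\sum_a(g_a^2B_a+Y_a)-\frac{t'}2(H-E)+\frac1{\sqrt k}\sum_a\Theta_a .$$
Given the $g_a$ and $D_a$, the $\Theta_a$ are independent, centered and $O_\prec(t^{3/2})$. After weighting by $R^{1/2}$ on both sides, the last two terms are therefore $O_\prec(\sqrt t)$.

The summands of the first term are independent and centered given the $U_a$, because $\mathbb ED^2=1$. Symmetrization, the Khintchine inequality and (4.1) bound the weighted first term by $O_\prec(\eta_0^{1/4})=O_\prec(\zeta^2)$. The last claim follows from (4.1) and $A_a'-A_a=\sqrt{t'}g_aB_a+O_\prec(t)$. ∎

## 5. Passing to the next scale

Fix an $\ell$-regular state and make a move of variance $t$. We show that, w.h.p. on the event of Lemma 4.2 and $\|H'\|\le L^2$, the new state is $(\ell+1)$-regular. The two states have the same law, so Proposition 3.1 follows by induction.

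### 5.1 Change of variables

Fix $E$. Put $\eta':=\eta/K$ and $s(E):=\sqrt{t/k}\sum_ag_ac_a=O_\prec(\sqrt t)$. We verify the new hypotheses at the energy $E+s(E)$. It suffices to treat $E,z,w$ in polynomially fine nets. Indeed, all quantities are $N^C$-Lipschitz, all bounds below hold with room to spare, and the range of the continuous map $E\mapsto E+s(E)$ contains $I_{\ell+1}$.

For $z\in\mathcal D(E,\eta')$, set $\omega:=z+t(m(z)+E/2)$. Since $\operatorname{Re}m(E)=-E/2$, we have $\omega\in\mathcal D(E,\eta)$. With $f:=f_\omega$ and $W:=k^{-1/2}\sum_ag_aX_a$, Lemma 4.2 gives
$$F_z:=R^{-1/2}G'(z+s)R^{-1/2}=\big(f^{-1}+W+m(z)\varrho+R^{1/2}\Theta R^{1/2}\big)^{-1}.\tag{5.1}$$
Replacing $m(z)$ by $m(\omega)$ or $m(z+s)$ costs at most $\zeta$, and we do so freely. Write $z_*:=E+\mathrm i\eta'$ and $F_*:=F_{z_*}$.

Let $J:=R^{-1/2}R'^{1/2}$ and $\mathcal JY:=JYJ^*$. Then
$$\tau'=K\tau,\qquad\varrho'=K^{-1}\mathcal J^*\varrho,\qquad\mathcal Jf'_{z+s}=F_z,\qquad JJ^*\prec\int_{\eta'}^1\operatorname{Im}F_{E+\mathrm iy}\frac{\mathrm dy}y ,\tag{5.2}$$
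$$X_a'=K^{-1/2}\mathcal J^*\big(X_a-\sqrt k\,q_a\varrho+\delta X_a\big),\qquad q:=\frac{V^*\operatorname{Im}F_*}{\tau(\varrho\operatorname{Im}F_*)} .\tag{5.3}$$
We will see that $\|F_z\|\le K^C$ and $\tau(\varrho\operatorname{Im}F_*)\asymp1$. Given this, $\delta X_a$ satisfies (3.5) with $\xi=K^C\zeta$.

### 5.2 Expansion of the resolvent

Write $W=\mathfrak a+\mathfrak a^*$, with $\mathfrak a:=k^{-1/2}\sum_aX_a\otimes b_a$. We truncate all series at degree $j_*:=\lceil KL^2\rceil$. In applications of (3.6), every intermediate vector then has at most $M:=K^2$ particles. Norms on Fock space are understood with this restriction.

Let $\mathsf x:=k^{-1/2}\sum_aX_a\otimes\langle a|$ and $\mathsf y:=k^{-1/2}\sum_aX_a\otimes|a\rangle$ act on auxiliary copies of $\mathbb C^k$. Then $\mathsf xf\mathsf y=\Phi(f)$ if they use the same copy, and $\mathsf xf\mathsf y=e(f)$ otherwise. With $\mathsf b:=\sum_a|a\rangle\otimes b_a$, the commutation relations give
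$$\mathfrak af\mathfrak a^*=\Phi(f)+\mathsf b^*e(f)\mathsf b,\qquad\mathsf xf\mathfrak a^*=\mathsf b^*e(f),\qquad\mathfrak af\mathsf y=e(f)\mathsf b .$$
We call the five operators
$$\mathfrak E:=\mathfrak af\mathfrak a^*-m(z)\varrho,\qquad\mathsf xf\mathfrak a^*,\qquad\mathfrak af\mathsf y,\qquad\Phi(f)-m(z)\varrho,\qquad e(f)$$
*defects*. Adjoints of defects are defects. By (H1), a defect has norm at most $C(p+1)\varepsilon$ on $p$-particle vectors.

Put $u:=f\mathfrak a^*$ and $v:=\mathfrak af$.

**Lemma 5.1.** *We have $\|u^j\|+\|v^j\|\prec\exp(-cj\min\{1,|\operatorname{Im}z|/\eta\})$.*

*Proof.* Let $y:=\operatorname{Im}z>0$; the other case is the same. Since $f^*\varrho f=(t/\operatorname{Im}\omega)\operatorname{Im}f$, condition (H1) gives
$$u^*\varrho u\le\big(1-y/\operatorname{Im}\omega+Ct\big)\varrho+CM\varepsilon .$$
By (3.2), also $u^*u\prec\varrho+M\varepsilon$. Hence
$$u^*(\varrho+\sqrt\varepsilon)u\le(1-c\min\{1,y/\eta\})(\varrho+\sqrt\varepsilon),$$
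and we iterate. Finally, $v^*$ is the operator $u$ for $\bar z$. ∎

For a formal variable $\vartheta$ we have the factorization
$$f^{-1}+\vartheta W+\vartheta^2m(z)\varrho=(1+\vartheta v)f^{-1}(1+\vartheta u)-\vartheta^2\mathfrak E .$$
Write the inverse of the left side as $\sum_j\vartheta^jF^{(j)}$. The coefficient $F^{(j)}$ is a polynomial in $g$ of degree at most $j$. With $\Omega:=(1+\vartheta u)^{-1}$, $\Lambda:=(1+\vartheta v)^{-1}$ and $F^0:=\Omega f\Lambda$, we get
$$\sum_j\vartheta^jF^{(j)}=F^0+\vartheta^2F^0\mathfrak EF^0+O(K^C\varepsilon^2).\tag{5.4}$$
This holds in the submultiplicative norm $\sum_{j\le j_*}\mathrm e^{cj/K}\|Z^{(j)}\|$, for small $c$. Indeed, in this norm $F^0=O(K^C)$ by Lemma 5.1, while $\mathfrak E=O(K^C\varepsilon)$.

Thus the coefficients decay exponentially on the scale $K$, and truncation at $j_*$ causes errors smaller than any power of $N$. We now set $\vartheta=1$. By (3.6), the polynomial $\sum_{j\le j_*}F^{(j)}$ is an approximate inverse in (5.1). So w.h.p.
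$$F_z=\sum_{j\le j_*}F^{(j)}+O(K^C\zeta),\qquad\|F_z\|\le K^C .$$
In Fock space estimates, $F_z$ means this polynomial. When we differentiate or take expectations in $g$, we omit $\Theta$ from (5.1). Both replacements cost $O(K^C\zeta)$.

For $|\operatorname{Im}z|\ge\eta$, Lemma 5.1 gives $\|F_z\|\prec1$. Since $\eta'R'\le\eta|G'(E+s+\mathrm i\eta)|$, inequality (3.2) for $H'$ yields
$$\|J\|^2\prec K .\tag{5.5}$$

### 5.3 Long products do not see the defects

A *chain* is a product of a bounded number of factors $u^j$, $f$ and $f\mathsf y$, possibly with different spectral parameters. Its *depth* is the total number of factors $u$. Chains have norm $\prec1$. Put $r:=\lceil L\rceil+1$.

**Lemma 5.2.** *Let $\mathfrak c$ be a chain of depth at least $r$.*

1. *Let $Z\ge0$ act on $\mathbb C^N\otimes\mathcal V$, where $\mathfrak c$ does not act on $\mathcal V$. Then $\|\mathfrak c^*Z\mathfrak c\|\le K^C[Z]$, where $[Z]:=\|(\tau\otimes\mathrm{id})Z^2\|^{1/2}$.*
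2. *Every defect $\mathfrak d$ satisfies $\|\mathfrak d\mathfrak c\|\le\varepsilon^2$.*

*Proof.* (1) Let $\Phi^\circ:=\Phi-\sigma|\varrho\rangle\langle\varrho|$. The row $(b_a^*)_a$ has norm at most $\sqrt{M+1}$. Therefore
$$u^*Zu\le(M+1)\Phi(f^*Zf)\le CM[Z]+Z_1,\qquad Z_1:=(M+1)|\Phi^\circ(f^*Zf)| .$$
By (H2), $[Z_1]\le CM\delta_1[Z]\le\mathrm e^{-1}[Z]$. We repeat this along the chain. A factor $f$ or $f\mathsf y$ multiplies $[Z]$ by at most $C$. The scalar terms contribute $K^C[Z]$ in total, because the rest of the chain has norm $\prec1$. The final remainder $Z'$ satisfies
$$\|Z'\|\le N[Z']\le CN\mathrm e^{-(r-1)}[Z]\le C[Z].$$
Depth $r-1$ is enough for this argument.

(2) The same argument works with the larger norm $\{Z\}:=((\tau\otimes\operatorname{Tr})Z^2)^{1/2}$. In this version the chain may contain a factor $\mathsf y$ that creates a copy of $\mathbb C^k$ on which $Z$ acts. That step multiplies $\{Z\}$ by at most $C\|\mathsf y\|^2\prec1$.

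For $\mathfrak d=\Phi(f)-m(z)\varrho$, condition (H3) gives $\{\mathfrak d^*\mathfrak d\}\le C\delta_3$. For $\mathfrak d=e(f)$, conditions (H2) and (3.3) give
$$\{\mathfrak d^*\mathfrak d\}^2=\frac1{k^2}\sum_{a,b}\|\Phi(f^*X_aX_bf)\|_2^2\le C\delta_1^2\|\Phi(1)\|_2^2+C\|V^*V\|_{HS}^2\prec\delta_1^2 .$$
In both cases $\|\mathfrak d\mathfrak c\|\le K^C\delta_3^{1/2}=K^C\varepsilon^4$.

It remains to bound $e(f)\mathsf b\mathfrak c$. Commuting $\mathsf b$ through the chain gives $\mathfrak c\mathsf b$, plus at most $Cj_*$ chains in which one $\mathfrak a^*$ is replaced by $\mathsf y$. Each term is covered by the case just treated. ∎

### 5.4 Products of resolvents

We let copies of the construction act on different indices of a tensor, with the same Fock space. On a column index we use transposed matrices, which satisfy the same hypotheses. For two indices, the commutator $[\mathfrak a_1,\mathfrak a_2^*]$ is $\Phi$ if the pair is active, and $T$ or its transpose otherwise.

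By (3.4), for a fixed unit tensor $S$ and a unit Fock vector $\psi$,
$$\|\mathfrak a(S\otimes\psi)\|\le K^C\sqrt\varepsilon .$$
Write $\approx$ for equality up to $O(K^C\sqrt\varepsilon)$ in norm. Then $\Lambda|S\rangle\approx|S\rangle$ and $\langle S|\Omega\approx\langle S|$.

Consider an active pair, with spectral parameters $z,w$ and corresponding points $\omega,\omega'$. Set
$$\mathcal K:=F_1F_2,\qquad\mathcal N:=\Omega_1\Omega_2f_1f_2\Lambda_1\Lambda_2,\qquad d:=1-\sigma t\langle G(\omega)G(\omega')\rangle .$$
Thus $\mathcal KY=F_zYF_w$.

To compute $d$, apply (H2) and (H3) to $f_\omega\varrho f_{\omega'}=t(f_\omega-f_{\omega'})/(\omega-\omega')$. If $|\omega-\omega'|<\delta_3^{1/2}\eta$, first move $\omega'$ vertically by $2\delta_3^{1/2}\eta$. We obtain
$$d=1-t\,\frac{m(\omega)-m(\omega')}{\omega-\omega'}+O(\delta_3^{1/2}).$$
If $z,w$ lie in the same half plane, then $d=1+O(\delta_3^{1/2})$. Otherwise
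$$d=\frac{z-w}{\omega-\omega'}+O(\delta_3^{1/2}),\qquad|d|\asymp\min\{1,|z-w|/\eta\}\ge1/K .$$

The commutation relation gives
$$\Lambda_1\Omega_2-\Omega_2\Lambda_1=\Lambda_1\Omega_2\,f_2\Phi f_1\,\Omega_2\Lambda_1=\Omega_2\Lambda_1\,f_2\Phi f_1\,\Lambda_1\Omega_2 .\tag{5.6}$$
Insert the first form into $F_1^0F_2^0$ and use (H2). This yields $\mathcal K\approx\mathcal N+\sigma\mathcal K|\varrho\rangle\langle\varrho|\mathcal N$. Since $1-\sigma\langle\varrho|\mathcal N|\varrho\rangle\approx d$, we can solve this equation:
$$\mathcal K|\varrho\rangle\approx d^{-1}\mathcal N|\varrho\rangle,\qquad\langle\varrho|\mathcal K\approx d^{-1}\langle\varrho|\mathcal N,\qquad\mathcal K-\sigma d\,\mathcal K|\varrho\rangle\langle\varrho|\mathcal K\approx\mathcal N .\tag{5.7}$$
For an inactive pair, simply $\mathcal K\approx\mathcal N$.

In particular $\langle\varrho|\mathcal K|\varrho\rangle\approx(1-d)/(\sigma d)$. We also have the resolvent identity
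$$\mathcal K\varrho=t\,\frac{F_z-F_w}{z-w}.\tag{5.8}$$
Taking $z=\bar w=z_*$ shows that $\operatorname{Im}\langle G'(z_*+s)\rangle=\tau(\varrho\operatorname{Im}F_*)\approx\operatorname{Im}m(E)$. This proves **(H0)**.

The following observation removes the factor $1/d$. Let $Q$ be a linear map on $L^2$ with $\|Q\mathcal K\varrho\|\le\xi/|d|$ for all $z,w$. Put
$$q_Q:=\frac{Q\operatorname{Im}F_*}{\tau(\varrho\operatorname{Im}F_*)},\qquad Q^\circ:=Q-q_Q\langle\varrho| .$$
Then
$$\|q_Q\|\le C\xi,\qquad\|Q^\circ\mathcal K\varrho\|\le C\xi\quad\text{for all }z,w .\tag{5.9}$$
The first bound is (5.8) at $z=\bar w=z_*$. For the second, (5.8) shows that $z\mapsto Q^\circ F_z$ is $C\xi/t$-Lipschitz in each half plane. Its values at $z_*$ and $\bar z_*$ coincide, so the bound extends to opposite half planes.

Call a contraction $Q$, independent of $g$, *thin* if $[Q^*Q]\le\gamma^{1/5}$, with the partial trace taken over either index. Every contraction of rank one is thin, because then $[Q^*Q]\le n^{-1/2}$.

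**Lemma 5.3.** *If $Q$ is thin, then w.h.p.*
$$\|q_Q\|\prec1,\qquad\|Q^\circ\mathcal J\|\prec1,\qquad\|\langle\varrho|\mathcal J\|\le C\sqrt K .$$
*For an inactive pair, $\|Q(J\otimes J)\|\prec1$.*

*Proof.* Expand $Q\Omega_1\Omega_2$ into terms $\pm Qu_1^iu_2^j$. Those with $i,j<r$ sum to $O_\prec(1)$. The factors $u_1,u_2$ commute, so each other term is at most $K^C\gamma^{1/10}$ by Lemma 5.2(1). Hence $\mathcal N$ has norm $\prec1$ between any two of $Q$ and $\langle\varrho|$.

By (5.7) and (3.6), the same holds w.h.p. for $\mathcal K-\sigma d\,\mathcal K|\varrho\rangle\langle\varrho|\mathcal K$, and also $\|Q\mathcal K\varrho\|\prec1/|d|$. Now (5.9) gives $\|q_Q\|\prec1$ and $\|Q^\circ\mathcal KQ^{\circ*}\|\prec1$. Applying (5.2) on both indices gives $\|Q^\circ\mathcal J\|\prec1$.

The third bound follows from $\mathcal J^*\varrho=K\varrho'$, $\tau'=K\tau$ and (H0) at the new scale. The inactive case is the same, without the rank-one term. ∎

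### 5.5 Verification of the hypotheses

We use repeatedly the stability statement after (3.5).

**(H4).** Let $V_2|a,b\rangle:=X_afX_b/k$. By (H2),
$$\|V_2\|^2\le n^{-1}\|\Phi(f\otimes\bar f)\Phi\|_{HS}\prec\delta_1\gamma+n^{-1}.$$
Hence $\|V^*u_i\|\le K^C(\delta_1\gamma+n^{-1})^{1/2}$ for $i=1,2$. By (5.7) and (3.6),
$$V^*\mathcal K\varrho=d^{-1}\phi(\omega,\omega')+O\big(K^C(\varepsilon\gamma+n^{-1})^{1/2}\big)=O(\nu/|d|).$$
Thus (5.9) with $Q=V^*$ gives $\|q\|\le C\nu$. By (5.3),
$$\|\phi'\|\le CK^{-1/2}\nu+K^C\zeta .$$
It also follows that the last two terms in (5.3) satisfy (3.5) with $\xi=K^C\nu$. This is much smaller than $\delta_1$, so we ignore these terms when verifying (H1)–(H3).

The same terms change $\Gamma'$ by at most $K^C(\nu\gamma^{1/2}+\zeta)=o(\gamma/L)$, and its trace by $o(1/L)$. So it suffices to study $\tilde\Gamma:=V^*\mathcal KV$. The vacuum expectation of (5.7) is
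$$\mathbb E\mathcal K\approx f_1f_2+\sigma d^{-1}f_1f_2|\varrho\rangle\langle\varrho|f_1f_2 .$$
With (3.3), this gives
$$\|\mathbb E\tilde\Gamma-\Gamma(\omega,\omega')\|_{HS}\le CK\nu^2+K^C\sqrt\varepsilon\,\gamma=o(\gamma/L),$$
and the traces differ by $o(1/L)$.

To bound the fluctuations, use $\partial_aF=-k^{-1/2}FX_aF$. The sum $\sum_a\|\partial_a\tilde\Gamma\|_{HS}^2$ is controlled by expressions
$$k^{-3}\sum_{a,b,c}|\tau(X_aFX_cFX_b\hat F)|^2=n^{-2}\operatorname{Tr}\big[\Phi\,\mathbb F\,\Phi\,\mathbb F\,\Phi\,\hat{\mathbb F}\big],$$
where $\{F,\hat F\}=\{F_z,F_w\}$ and $\mathbb F:=F\otimes\bar F$. Applying (H2) to one factor $\Phi$ bounds this by $K^C(\delta_1\gamma^2+n^{-2})$. Similarly,
$$\sum_a|\partial_a\operatorname{Tr}\tilde\Gamma|^2\le K^C\|V\|^2\|\Phi(1)\|_2^2\le K^C\gamma .$$
Here we used $\|\Phi(Y)\|_2\le\|Y\|\,\|\Phi(1)\|_2$. Now (3.7) proves (H4).

**(H1).** Let $Z:=\mathsf xF_z\mathsf y$, with $m(z)\varrho$ subtracted if the two auxiliary copies coincide. We must bound $K^{-1}J^*ZJ$. Let $Z^{(j)}$ be the part of $Z$ that comes from $F^{(j)}$.

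Insert (5.4). A factor $u$ next to $\mathsf x$, a factor $v$ next to $\mathsf y$, and the factor $\mathfrak E$ each produce a defect. Terms with two defects are $O(K^C\varepsilon^2)$. Up to this error, $Z^{(j)}$ is a sum of at most $j+2$ terms $\mathfrak c_1^*\mathfrak d\mathfrak c_2$, where $\mathfrak d$ is a defect and the two chains have total depth at least $j-2$. Lemma 5.2(2) therefore gives
$$Z=Z_\le+O(K^C\varepsilon^2),\qquad Z_\le:=\sum_{j\le2r+2}Z^{(j)},\qquad\|Z_\le u^i\|\le K^C\varepsilon^2\quad(i\ge r).$$
The polynomial $Z_\le$ has degree $O(L)$. For it, (3.6) involves only $O(L^5)$ particles, and hence $\|Z_\le(g)\|\prec\varepsilon$ w.h.p.

Now expand $Z_\le F_wZ_\le^*$ in the coefficients of $F_w$. The terms with $j<2r$ are products of random matrices that we have already bounded, and they sum to $O_\prec(\varepsilon^2)$. For $j\ge2r$, each monomial $u^ifv^{j-i}$ has $i\ge r$ or $j-i\ge r$. These terms contribute $O(K^C\varepsilon^3)$ in Fock norm.

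By (5.2), we conclude that $\|ZJ\|\prec\varepsilon$. Together with (5.5), this gives
$$\|K^{-1}J^*ZJ\|\prec K^{-1/2}\varepsilon .$$

**(H2).** Write $\Phi^\circ=\delta_1Q^*\Upsilon Q$, with $Q:=|\Phi^\circ/\delta_1|^{1/2}$ and $\Upsilon$ a self-adjoint contraction. The normalized partial trace of $\Phi^2$ is at most $\|V\|^2\|\Phi(1)\|\prec\gamma$. Thus $[Q^*Q]\prec\gamma^{1/2}/\delta_1=\gamma^{1/4}$, and $Q$ is thin. By Lemma 5.3,
$$K^{-1}\mathcal J^*\Phi\mathcal J=\big(\sigma+\delta_1\langle q_Q,\Upsilon q_Q\rangle\big)K^{-1}\mathcal J^*|\varrho\rangle\langle\varrho|\mathcal J+O_\prec(K^{-1/2}\delta_1).$$
The operator in the first term is $|\varrho'\rangle\langle\varrho'|$ for the new scalar product. So $\sigma$ changes by $O_\prec(\delta_1)$. For $\beta=2$, the inactive case of Lemma 5.3 gives $\|T'\|\prec\delta_1/K$ in the same way.

**(H3).** Put $B:=\Phi(f)-\mu(\omega)\varrho$ and $\xi:=\tau(\varrho(F_z-f))$. We have $F_z-f=-F_z(W+m(z)\varrho)f$, and $\|W\|_2\prec1$ by (3.3). Hence (H2) gives
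$$\Phi(F_z)=(\mu(\omega)+\sigma\xi)\varrho+B+O(K^C\delta_1)\quad\text{in }L^2 .$$
Gaussian integration by parts gives
$$\mathbb E\xi=\mathbb E\,\tau\big(f\varrho F_z(\Phi(F_z)-m(z)\varrho)\big)=\mathbb E\big[(\mu(\omega)-m(z)+\sigma\xi)\,\tau(f\varrho F_z\varrho)\big]+O(K^C\delta_2).$$
By Section 5.4, $\tau(f\varrho F_z\varrho)\approx t\langle G(\omega)^2\rangle\approx0$. By (3.7), $\xi-\mathbb E\xi=O(K^C\gamma^{1/2})$. Therefore
$$|\xi|\le K^C(\sqrt\varepsilon\,\delta_3+\delta_2)=o(\delta_3/L).$$
Finally, apply Lemma 5.3 to $Q=\langle B|/\delta_2$. It shows that $K^{-1}\mathcal J^*B$ equals $O_\prec(\delta_2)\varrho'$ up to an error $O_\prec(K^{-1/2}\delta_2)$ in the new $L^2$ norm. This proves (H3).

**(H5).** Let $\ell\ge\ell_1$. The map $K^{-1}\mathcal J^*\otimes\mathcal J^*$ sends $\mathfrak B$ to $\mathfrak B'$. The term $q$ in (5.3) changes $T'$ by an element of $\mathfrak B'$, and the term $\delta X$ changes it by $O(K^Cn\zeta)$. It therefore suffices to show that a fixed tensor $S$ with $\|S\|_{HS}\le1$ satisfies w.h.p.
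$$\operatorname{dist}_{HS}\big((\mathcal J^*\otimes\mathcal J^*)S,\mathfrak B'\big)\prec\sqrt K .\tag{5.10}$$

Choose a resolution of the identity into projections $P_l$ that commute with $H$. They have rank one, or rank two if $\beta=4$, and they are fixed by $\sharp$ if $\beta\ne2$. For an active pair let $\Pi_{ij}:=\sum_lP_l^{(i)}P_l^{(j)}$. These projections commute. They are thin, since $[\Pi_{ij}]^2\le2/n$. Decomposing $S$ with respect to the active pairs in $\{1,2,3\}$, we are left with two cases.

*Case 1: $S=\Pi_{ij}S$ for some active pair.* The complementary pair is also active. Write $S=\sum_le_l\otimes S_l$, with $e_l$ an orthonormal basis of the range of $\Pi_{ij}$. Apply Lemma 5.3 to each rank-one map $\langle S_l|/\|S_l\|$. This gives
$$(1\otimes\mathcal J^*)S=x\otimes\mathcal J^*\varrho/\sqrt n+O_\prec(1),\qquad x=\Pi_{ij}x,\qquad\|x\|_{HS}\prec1 .$$
Now apply Lemma 5.3 to $Q=\Pi_{ij}$. The result is a multiple of a pairing, up to an error $O_\prec(\sqrt K)$.

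*Case 2: $\Pi_{ij}S=0$ for all active pairs in $\{1,2,3\}$.* Use (5.5) on the fourth index and (5.2) on the other three. It then suffices to prove that $\langle S|F_1F_2F_3|S\rangle=O(1)$.

For an active pair we have $\langle\varrho_{ij}|f_if_j|S\rangle=0$, because $f_i^*f_j^*\varrho_{ij}$ lies in the range of $\Pi_{ij}$. So (5.7) gives $F_2F_3|S\rangle\approx\Omega_2\Omega_3f_2f_3|S\rangle$. Also $\langle S|F_1\approx\langle S|f_1\Lambda_1$. The second form of (5.6) gives $\langle S|f_1\Lambda_1\Omega_i\approx\langle S|f_1\Lambda_1$ for $i=2,3$. Hence
$$\langle S|F_1F_2F_3|S\rangle\approx\langle S|f_1f_2f_3|S\rangle=O(1).$$

This proves (5.10) and completes the proof of Proposition 3.1. ∎

Part (1) of Theorem 2.1 follows from (H0) at level $\ell_*$, by integrating over the energy.

## 6. Local statistics

### 6.1 Comparison of Gaussian perturbations

In the next lemma $H$ is any deterministic Hermitian matrix. We use the notation of Section 3.2 with any $t\asymp\eta$, and we put $f_*:=f_{E+\mathrm i\eta}$.

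**Lemma 6.1.** *There is a constant $C_*$ with the following property. Assume that $\|H\|\le N$, $cK\le n\le N$ and $\tau(\varrho)\prec1$. Let $\mathsf W_0,\mathsf W_1$ be centered Gaussian Hermitian matrices. Put $\Psi_i(Y):=\mathbb E\mathsf W_iY\mathsf W_i$ and $\Psi:=\Psi_1-\Psi_0$. Suppose that*
$$\Psi_i(1)\prec\varrho+K^{-1},\qquad\tau(\Psi_i(1))\prec1,\qquad\Psi(\operatorname{Re}f_*)=b\varrho+Z+Z',$$
*with $b$ real and $|b|\prec1$. Suppose also that the following are at most $n^{-C_*}$:*

* *$\|Z\|$, $\|Z'\|_2$ and the norm of $\Psi$ on $L^2$;*
* *the norm on $L^2$ of the difference of the two bilinear forms $\mathbb E\,\tau(\mathsf W_iY)\tau(\mathsf W_iY')$.*

*Then, uniformly for $|x-E|\le\sqrt K\eta$, the matrices*
$$H+R^{-1/2}\mathsf W_1R^{-1/2}\qquad\text{and}\qquad H+R^{-1/2}\mathsf W_0R^{-1/2}-bt$$
*have asymptotically the same eigenvalue process around $x$ on the scale $1/N$. This remains true if a random matrix of norm at most $n^{-C_*}$ is added to $\mathsf W_1$.*

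*Proof.* Take the two Gaussian matrices independent, and interpolate by
$$\mathsf W_\theta:=\sqrt\theta\,\mathsf W_1+\sqrt{1-\theta}\,\mathsf W_0-(1-\theta)b\varrho .$$
Let $F_z:=(f_z^{-1}+\mathsf W_\theta)^{-1}$. The normalized trace of the interpolating resolvent is $\tau(\varrho F_z)$.

Put $z_1:=E+\mathrm iK\eta$. The Khintchine inequality gives $\||f_{z_1}|^{1/2}\mathsf W_\theta|f_{z_1}|^{1/2}\|\prec K^{-1/2}$ w.h.p. Hence $\|F_{z_1}\|\le2$. We expand around $z_1$, using the resolvent identity once on each side, and we use $\|\mathsf W_\theta\|_2\prec1$. For $|z-E|\le K\eta$ this gives
$$\|F_z\|+\|F_z-\operatorname{Re}f_*\|_2\le n^C\big(1+(N|\operatorname{Im}z|)^{-1}\big)^C .$$

For $\varphi\in C_c^\infty$, express $\operatorname{Tr}\varphi(N(\cdot-x))$ by the Helffer–Sjöstrand formula. Choose an almost analytic extension of high order, so that the negative powers of $N|\operatorname{Im}z|$ are integrable. Now differentiate $\mathbb E\exp(\mathrm i\operatorname{Tr}\varphi)$ in $\theta$ and integrate by parts. Two kinds of term arise. The first is
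$$\tau\big(F_z\varrho F_z(\Psi(F_z)-b\varrho)\big).$$
The second is the difference of the two bilinear forms, evaluated at $F_z\varrho F_z$ and $F_w\varrho F_w$. After integration, both are $O(n^{C-C_*})$.

A further perturbation of norm $n^{-C_*}$ preserves the bounds on $\|F_z\|$, and it changes $\operatorname{Tr}\varphi$ by $O(n^{C-C_*})$. ∎

### 6.2 Local equilibrium of the Dyson Brownian motion

We need local equilibrium at polylogarithmic times and in all three symmetry classes. We give a short proof, based on the coupling of [BEYY, LY].

We use the local law of Huang and Landon [HL, Theorem 3.1], with zero potential. Let $H$ be deterministic with $\|H\|\le1$, and let $s\le L^{-2}$. Let $m_s$ be the Stieltjes transform of the free convolution of the spectral measure of $H$ with the semicircle law of variance $s$. Then w.h.p.
$$|\langle(H+\sqrt sW_\beta-z)^{-1}\rangle-m_s(z)|\prec(N\operatorname{Im}z)^{-1}\tag{6.1}$$
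for bounded $z$ with $\operatorname{Im}z\ge1/N$ and $N\operatorname{Im}z\operatorname{Im}m_s(z)\ge L^C$. By scaling, we may allow $\|H\|\le L^2$.

**Lemma 6.2.** *Fix an $\ell_*$-regular state, $E\in I$ and $\eta=\eta_{\ell_*}$. Let $\alpha=1+o(1)$ be deterministic, and let $t_1$ be uniform in $[K/N,2K/N]$. Let $x$ be uniform in an interval of length $\eta$ within distance $\sqrt K\eta$ of $E$. Then the eigenvalues of $H+\sqrt{\alpha(t+t_1)}\,W_\beta$, centered at $x$ and multiplied by $\tilde N\rho_{sc}(E)$, converge in law to $\mathrm{Sine}_\beta$. The convergence is uniform in these data.*

*Proof.* Let $s:=\alpha t$ and $H_1:=H+\sqrt sW_\beta$. By (H0) and the Poisson formula,
$$\operatorname{Im}\langle G(z)\rangle=\operatorname{Im}m(E)+o(1)\qquad\text{for }|\operatorname{Re}z-E|\le K\eta,\ \ \eta\le\operatorname{Im}z\le K\eta .$$
By Cauchy's estimate, $s\langle G^2\rangle=o(1)$ well inside this region. Also $\langle R\rangle\prec1$. The relation $m_s(z)=\langle G(z+sm_s(z))\rangle$ now shows that, within distance $2\sqrt K\eta$ of $E$, the free convolution has density $\rho_{sc}(E)+o(1)$ and derivative $O(1/\eta)$.

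Divide the spectrum of $H_1$ in this region into windows of $N':=\lceil K^{4C_*+10}\rceil$ consecutive eigenvalues. Since $N'^2\le N\eta$, the law (6.1) and the Helffer–Sjöstrand formula show that each window is within $O_\prec(1/N)$ of an arithmetic progression. Similarly, the central $N'$ eigenvalues of a suitably scaled and shifted Gaussian matrix $\hat H_1$ are within $O_\prec(1/N)$ of the same progression.

Condition on $H_1$. Let $\Pi$ be the spectral projection onto one window, of width $w\asymp N'/N$. We compare an independent noise $\sqrt{\alpha t_1}W_\beta$ with its compression $\sqrt{\alpha t_1}\,\Pi W_\beta\Pi$. To do so, apply Lemma 6.1 on the scale $K/N$, at an energy $x$ whose distance from the ends of the window is at least $w/K$. The bound $\tau(\varrho)\prec1$ follows from (6.1). For the full noise,
$$\mathbb E\,\mathsf WY\mathsf W=\varrho\,\tau(\varrho Y)+c_\beta n^{-1}\varrho Y^\sharp\varrho,\qquad c_1=1,\quad c_2=0,\quad c_4=-1 .\tag{6.2}$$
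For the compressed noise, $\varrho$ is replaced by $\Pi\varrho$. We have $\|(1-\Pi)\varrho\|\le CK^2/N'$ and $\|(1-\Pi)\varrho\|_2^2\prec K^2/N'$. So the hypotheses hold, with
$$b(x)=\operatorname{Re}\langle(1-\Pi)(H_1-x-\mathrm iK/N)^{-1}\rangle .$$
The shift $\alpha t_1b(x)$ is $o(w/K)$, and its derivative in $x$ is $o(1)$. It therefore does not affect the process seen from a uniform point of the window. The same argument applies to $\hat H_1$.

We have reduced the problem to two Dyson Brownian motions $x_i$ and $y_i$ with $N'$ particles, started from $H_1$ and $\hat H_1$ respectively. Drive them by the same Brownian motions. Then $v_i:=x_i-y_i$ satisfies
$$\dot v_i=-\frac1{\tilde N}\sum_{j\ne i}\frac{v_i-v_j}{(x_i-x_j)(y_i-y_j)} .$$
By the maximum principle, $|v_i|\prec1/N$ at all times. Write $\Delta x_i:=x_{i+1}-x_i$. Differentiating $\sum_iv_i^2$ and keeping only neighboring pairs, we obtain
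$$\int_0^\infty\sum_i\frac{(\Delta x_i-\Delta y_i)^2}{\Delta x_i\,\Delta y_i}\,\mathrm ds\le\frac{\tilde N}2\sum_iv_i(0)^2\prec\frac{N'}N .$$
At the random time $\alpha t_1$, the summand therefore has mean $O_\prec(1/K)$ per index. Hence $\Delta x_i/\Delta y_i=1+o(1)$, except for $o(N')$ indices.

Seen from a uniform point, the $y_i$ converge to $\mathrm{Sine}_\beta$, because $\hat H_1$ plus the full noise is a Gaussian ensemble. In particular, the exceptional gaps and their neighbors cover only $o(w)$ of the window. The piecewise linear map $y_i\mapsto x_i$ thus has derivative $1+o(1)$ in measure, and it moves points by $o(w)$. It follows that the $x_i$ have the same limit. ∎

### 6.3 Conclusion of the proof of Theorem 2.1

Fix a state that is regular at all levels. Let $E\in I$ and $\eta=\eta_{\ell_*}$, and put $\mathsf W_1:=k^{-1/2}\sum_ag_aX_a$. Let $\mathsf W^\beta$ be the orthogonal projection of $\sqrt tR^{1/2}W_\beta R^{1/2}$ onto $\varrho^\perp$. In the original variables, this projection subtracts from $\sqrt tW_\beta$ a scalar of size $O_\prec(1/N)$.

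*Step 1: the covariance.* Let $\mathcal P$ be the orthogonal projection onto the matrices that are orthogonal to $\varrho$ and, if $\beta\ne2$, fixed by $\sharp$. Then $\mathcal P\otimes\mathcal P$ fixes $T$ and annihilates $\varrho\otimes Y$ and $Y\otimes\varrho$. It maps each pairing to a multiple of $T^\beta:=\mathbb E\,\mathsf W^\beta\otimes\mathsf W^\beta$. By (H5), there is a real $\alpha$ with
$$\|T-\alpha T^\beta\|_{HS}\le h_{\ell_*}\le\zeta^{1/20}.\tag{6.3}$$
Testing (H2) against $\varrho$ gives $\alpha=1+o(1)$. Set $\mathsf W_0:=\sqrt\alpha\,\mathsf W^\beta$. The bounds (3.3) and (6.3) verify all hypotheses of Lemma 6.1, except for the one on $\Psi(\operatorname{Re}f_*)$.

*Step 2: the distant spectrum.* Choose a scale $w=\eta_\ell$ with $K^{A_4}\le Nw\le K^{A_4+1}$, and put $\hat f:=f_{E+\mathrm iw}$. Since $\|f_*-\hat f\|_2\le Cw/\eta$, the term $\Psi(f_*-\hat f)$ is small enough in $L^2$ by (6.3). Next, $\|\varrho\hat f\|\le C\eta/w$. Hence (6.2), with its rank-one correction from the projection, gives
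$$\Psi_0(\hat f)=\alpha\langle G(E+\mathrm iw)\rangle\varrho+O(\eta/w).$$

To treat $\Psi_1(\hat f)$ we use (H1) at the scale $w$, where the centering is different. For consecutive levels $\ell'$ and $\ell'+1$ between $\ell$ and $\ell_*$, the definition of $c_a$ and (3.3) give
$$\Big(\frac1k\sum_a|c_a(E,\eta_{\ell'+1})-c_a(E,\eta_{\ell'})|^2\Big)^{1/2}\le K^C(\eta_{\ell'}\gamma)^{1/2}\le K^{C+A_2/2}N^{-1/2}.$$
At the scale $w$, the total change of centering thus satisfies (3.5) with $\xi=K^{A_2}(Nw)^{-1/2}$. The weight $\varrho$ increases with the scale. So (H1) at the scale $w$ yields
$$\|\Psi_1(\hat f)-m(E+\mathrm iw)\varrho\|\prec\big(K^{A_2}/(Nw)\big)^{1/128}+K^{A_2}(Nw)^{-1/2}.$$
By the choice of $A_4$ and $A_5$, all these errors are far smaller than $n^{-C_*}$. Lemma 6.1 therefore applies.

*Step 3: the last move.* Make a move of variance $t+t_1$, with $t_1$ as in Lemma 6.2. This multiplies both covariances by the same factor $1+t_1/t$. Let $s(E):=\sqrt{(t+t_1)/k}\sum_ag_ac_a(E,\eta)$, and let $x$ be uniform in $[E,E+\eta]$.

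By Lemmas 4.2, 6.1 and 6.2, the unfolded spectrum of $H'$ around $x+s(E)$ converges to $\mathrm{Sine}_\beta$, uniformly in $E$. The deterministic shifts in these lemmas are $O_\prec(\eta)$, which Lemma 6.2 allows. The remaining random shift is $O_\prec(1/N)=o(\eta)$, and it disappears in the average over $x$.

Let $E$ run through a grid of mesh $\eta$ in $I$. As in Step 2, $c_a(E+\eta,\eta)-c_a(E,\eta)$ has root mean square $O_\prec(\sqrt{\eta\gamma})$. Hence w.h.p.
$$|s(E+\eta)-s(E)|\prec\eta\sqrt\gamma,\qquad|s(E)|\prec\sqrt\eta .$$
The shifted cells $[E,E+\eta]+s(E)$ thus tile $I$, up to gaps and overlaps of total length $o(1)$. Since $H'$ has the same law as $H$, part (2) follows.

*Step 4: spacings.* By part (1), the mean number of points in a fixed microscopic interval converges to the corresponding mean for $\mathrm{Sine}_\beta$. Together with part (2), this makes these counts uniformly integrable.

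Let $\mathcal O$ be continuous with compact support. Consider the sum of $\mathcal O$ over the gaps in a microscopic window of length $l$, divided by $l$. By the ergodicity of $\mathrm{Sine}_\beta$, it tends to $\int\mathcal Op_\beta$ in $L^1$, as first $N\to\infty$ and then $l\to\infty$. Averaging over the position of the window in $I$ proves part (3) for such $\mathcal O$. The limit is a probability measure, so the convergence extends to all bounded continuous $\mathcal O$. This completes the proof of Theorem 2.1. ∎
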